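\documentclass[10pt]{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ntn}[thm]{Notation}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\newenvironment{pf}{\noindent{{\em Proof: }}}{\qed \medskip}

\newcommand{\Pb}{\mathbf{P}}
\newcommand{\Ab}{\mathbf{A}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Ps}{\mathcal{P}^{\mathrm{sym}}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sw}{\mathrm{Sw}}
\newcommand{\wt}{\mathrm{wt}}
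\newcommand{\End}{\mathrm{End}}

\begin{document}
\pagestyle{plain}

\title{Subexponential counts of local systems and of families of curves over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $U$ be a curve of bounded gonality over a fixed finite field with $q$ elements, and let $b$ be twice its genus plus its number of punctures. We prove that $U$ carries only $q^{o(b)}$ tame semisimple local systems of given rank and weight whose Frobenius polynomials are integral over a number field of bounded degree. The same holds with prescribed wild ramification. Thus $\GL_r$ has only $\abs{N}^{o(1)}$ cusp forms of square-free level $N$ with a Hecke field of bounded degree, there are only $q^{o(b)}$ isogeny classes of tame abelian schemes of given dimension over $U$, and the smooth tame families of curves of given genus over $U$ have only $q^{o(b)}$ different point counts.
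\end{abstract}

\maketitle

\section{Introduction}
The numbers of points of the curves in a family over a finite field $k$ are the traces of Frobenius on a local system. In \cite{Berg}, Bergstr\"om used this to study the moduli space $\Hh_g$ of hyperelliptic curves as the genus grows, and his stable counts have since been explained and extended in \cite{BDPW} and \cite{MPPRW}. In this article we count the local systems themselves. A point of $\Hh_g$, of $\Mm_g$ or of $\mathcal A_g$ with values in a curve $U$ over $k$ gives a local system on $U$ with traces in $\Z$. We ask how many such local systems there can be when $k$ is fixed and $U$ becomes complicated. For instance, $U$ may be a hyperelliptic curve of large genus, or a line with many punctures.

This is the quantitative Shafarevich problem. For elliptic curves over $\Q$, Brumer-Silverman \cite{BS} predicted $O(N^{\epsilon})$ curves of conductor $N$, and the known bounds are fixed powers of $N$, see for instance Helfgott-Venkatesh \cite{HV}. It is natural to expect the same for motives of any fixed rank and weight. Over function fields, finiteness is due to Szpiro \cite{Sz} for curves and to Deligne \cite{EK} for local systems. The total number of local systems was studied by Drinfeld \cite{Dr} and Yu \cite{Yu}. In rank $2$ on a complete curve of genus $g$, the leading term of the formula is $q^{4g-3}$. For automorphic forms, results in the tradition of Serre \cite{Se} and Shin-Templier \cite{ST} show that those with a Hecke field of bounded degree have density zero.

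Our main result, Theorem~\ref{thm-main}, is that the expected bound $\abs{N}^{\epsilon}$ holds over function fields, in every rank and weight and over every finite field. The local systems need not come from any given moduli space. In the literature known to me there is no subexponential bound of this kind.

The proof has two parts. First we count the reductions modulo a prime $\ell$, which are covers of bounded degree. As in Ellenberg-Venkatesh \cite{EV}, a cover is recorded by symmetric functions of a generator, and as in Bombieri-Pila \cite{BP}, congruences force auxiliary polynomials to vanish. Our polynomials involve many derivatives of the generator, weighted as in Green-Griffiths \cite{GG}. A congruence then gains a factor $\sum 1/j$, while all losses are governed by $\sum 1/j^2$. This comparison is taken from Demailly's work on jet differentials \cite{Dem}, and the use of slopes together with a law of large numbers from Faltings-W\"ustholz \cite{FW}. I also recall interpolation with unknown derivatives from the list decoding of Reed-Solomon codes.

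Next we count the lifts of one reduction. These are controlled by a value of the adjoint $L$-function, a principle that goes back to Hida \cite{Hi}, see also de Jong \cite{dJ}. This value is exponentially large. But by the work of Lafforgue \cite{La} it is the same for every $\ell$, and so it cannot be very divisible by each of many primes.

We do not make the $o(b)$ explicit, we do not remove the bound on the gonality, and the method says nothing about number fields.

\section*{Outline}
Each item below is labelled by the number of its section.
\begin{itemize}
\item[$\star_2$] The local systems to be counted are defined and the main theorem is stated.
\item[$\star_3$] A local estimate is proved for symmetric polynomials in jets (Lemma~\ref{lem-local}).
\item[$\star_4$] This estimate is used to count representations in a fixed finite group.
\item[$\star_5$] The lifts of such a representation are bounded by an adjoint $L$-value.
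\item[$\star_6$] The two counts are joined by choosing the prime $\ell$.
\item[$\star_7$] Results are deduced for cusp forms, for families, and for points of $\Hh_g$.
\end{itemize}

\section{Local systems with small trace fields} \label{sec-main}
Let $k$ be a field with $q$ elements and of characteristic $p$. Let $X$ be a smooth, projective and geometrically connected curve over $k$ of genus $g_X$, with a separable morphism $t:X\to\Pb^1$ of degree at most $n$. Let $B$ be a finite set of closed points, and put $U:=X\setminus B$, $\bar U:=U\otimes\bar k$ and $\Gamma:=\pi_1(U)$. Write $P_v$ for the wild inertia group at $v$.

Fix a prime $\ell_0\neq p$ and an embedding of $\Qb$ into $\Qb_\ell$ for every $\ell$. A local system is a continuous representation $\rho$ of $\Gamma$ over $\Qb_{\ell_0}$. For a closed point $x\in U$, let $f_{\rho,x}$ be the characteristic polynomial of the geometric Frobenius at $x$.

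\begin{dfn} A local system has \emph{type} $(r,d,w)$ if it is semisimple of rank $r$ and there is a number field $E$ of degree at most $d$ such that, for every $x$, the polynomial $f_{\rho,x}$ has coefficients in $\Oo_E$ and all complex conjugates of its roots have absolute value $q^{w\deg(x)/2}$. The field $E$ may depend upon $\rho$.
\end{dfn}

\begin{dfn} Let $\tau=(\tau_v)_{v\in B}$, where $\tau_v$ is a representation of $P_v$ of rank $r$ with finite image. Let $S(U,\tau)$ be the set of isomorphism classes of local systems of type $(r,d,w)$ with $\rho|_{P_v}\cong\tau_v$ for all $v\in B$. With $\Sw$ the Swan conductor, put
$$b(U,\tau):=2g_X+\sum_{v\in B}\bigl(1+\Sw(\tau_v)\bigr)\deg(v).$$
In the tame case, where all $\tau_v$ are trivial, we write $b(U)$.
\end{dfn}

\begin{thm} \label{thm-main} For every $\epsilon>0$ there is a constant $C=C(q,n,r,d,w,\epsilon)$ such that, for all $X$, $U$ and $\tau$,
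$$\abs{S(U,\tau)}\leq C\,q^{\epsilon\, b(U,\tau)}.$$
\end{thm}

\begin{exa} Let $X=\Pb^1$. If $p$ is odd there are at least $2^{\abs{B}-1}$ quadratic characters of $\Gamma$, and $\abs{B}$ can be of order $b(U)/\log b(U)$. So no polynomial bound is possible. The wild ramification has to be prescribed, because the Artin-Schreier characters of $\Ab^1$ of conductor at most $b$ are exponentially many and all have traces in $\Q(\zeta_p)$.
\end{exa}

Adding the poles of $t$ to $B$ increases $b(U,\tau)$ by at most $n$ and keeps distinct local systems distinct. We may therefore assume that $U$ is affine. Let $b\geq2$ be an integer with $b\geq b(U,\tau)$. We will use the following two known results.

\begin{thm}[{\cite[Thm.~VII.6]{La}, \cite[Thm.~9.8]{DeC}}] \label{thm-comp} For each $\rho\in S(U,\tau)$ and each prime $\ell\neq p$ there is a semisimple representation $\rho_\ell$ of $\Gamma$ over $\Qb_\ell$ with the same polynomials $f_{\rho,x}$. Its restriction to $P_v$ has the same character as $\tau_v$.
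\end{thm}

Lafforgue treats irreducible representations with determinant of finite order. Each constituent of $\rho$ is the twist of one of these by a character $c^{\deg}$. Here $c$ is algebraic and a unit away from $p$, since the roots of $f_{\rho,x}$ divide a power of $q$. So the twist makes sense for every $\ell\neq p$.

\begin{thm}[{Deligne, \cite[Thm.~5.1]{EK}}] \label{thm-sep} If $\rho\neq\rho'$ in $S(U,\tau)$, then $f_{\rho,x}\neq f_{\rho',x}$ for some $x$ of degree at most $C(r)\log b$.
\end{thm}

\section{Symmetric polynomials in jets} \label{sec-jets}
Fix an integer $m\geq1$. Here and in Sections~\ref{sec-gen} to \ref{sec-count}, the letter $C$ denotes constants that depend only upon $m$. In particular they do not depend upon the numbers $s$ and $W$ below.

\subsection{Weights} Let $s\geq1$ and $\kappa:=p^s$. Take variables $X_{ij}$ for $1\leq i\leq m$ and $0\leq j<\kappa$, and give $X_{ij}$ the weight $j+1$. Let $\Mm$ be the set of monomials of weight at most $W$, and let $\Pp(A)$ be their span over a field $A$. The group $\s_m$ permutes the index $i$. The invariants $\Ps(A)$ have the orbit sums as a basis, so their dimension $R$ satisfies $\abs{\Mm}\leq m!\,R$.

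\begin{ntn} For a set $I$ of variables, let $\deg_I$ be the total degree in these variables and put $H(I):=\sum_{X_{ij}\in I}1/(j+1)$. Write $H$ for the value on the set of all variables, and put $u:=W/(m\kappa+1)$.
\end{ntn}

\begin{lem} \label{lem-conc} If $W$ is large in terms of $m$ and $\kappa$, then for every $I$,
$$\frac1{\abs{\Mm}}\sum_{M\in\Mm}\bigl(\deg_I(M)-uH(I)\bigr)^2\leq 2m\,u^2\quad\text{and}\quad \frac1{\abs{\Mm}}\sum_{M\in\Mm}\bigl(W-\wt(M)\bigr)\leq 2u.$$
\end{lem}
\begin{pf} For $M=\prod X_{ij}^{a_{ij}}$, consider the $m\kappa+1$ numbers $(j+1)a_{ij}/W$ and $1-\wt(M)/W$. As $W\to\infty$ they become equidistributed in the standard simplex. On the simplex each coordinate has mean $1/(m\kappa+1)$ and variance less than the square of this mean, and distinct coordinates have negative covariance. After division by $u^2$ and $u$, the two averages thus have limits at most $\sum_{X_{ij}\in I}(j+1)^{-2}<2m$ and $1$ respectively.
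\end{pf}

We fix such a $W$ for each $s$.

\subsection{Discs} Put $\K:=\bar k(t)$. For a place $v$ of $\K$, let $\K_v$ be the completion, $\Oo_v$ its ring of integers, and $\pi$ the uniformizer $t-t_0$ or $1/t$. Extend $v$ to a separable closure, with $v(\pi)=1$. The substitution $t\mapsto t+h$ extends uniquely to the separable closures of $\K$ and $\K_v$ as a ring homomorphism
$$\alpha\mapsto\alpha(h)=\sum_{j\geq0}D_j\alpha\cdot h^j,\qquad D_0\alpha=\alpha.$$
The Hasse derivatives $D_j$ commute with the Galois action. They preserve $\Oo_v$ for every $v$, including $v=\infty$.

Let $L$ be an \'etale algebra of degree $m$ over $\K$ or $\K_v$, with homomorphisms $\sigma_1,\ldots,\sigma_m$ to the separable closure. The \emph{jet} of $c\in L$ is $J(c):=(D_j\sigma_ic)_{ij}\in\Ab^{m\kappa}$. We view a point of $\Ab^{m\kappa}$ as a column $z(h)$ of $m$ power series modulo $h^\kappa$. For a basis $e=(e_1,\ldots,e_m)$ of $L$, put $\Phi:=(\sigma_ie_l)_{il}$ and define an invertible affine map by
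$$\varphi_{c,e}(z):=J(c)+\Phi(h)z(h).$$
A coordinate of order $j$ of the image involves only coordinates of order at most $j$. Hence $\varphi_{c,e}^*:P\mapsto P\circ\varphi_{c,e}$ preserves $\Pp$. If $P$ is symmetric with coefficients in the ground field, then $\varphi_{c,e}^*P$ does not depend upon the ordering of the $\sigma_i$. It is therefore Galois invariant and has coefficients in the ground field.

\begin{dfn} Let $L$ be as above, over $\K_v$, with maximal order $\Oo_L$ and discriminant exponent $\delta$. A \emph{disc} is a coset $\D=c+\Lambda$ of an $\Oo_v$-lattice $\Lambda\subset L$. For an integer $\beta\geq1$, it has \emph{size} at most $\beta$ if
$$\delta\leq\beta,\qquad c\in\pi^{-\beta}\Oo_L,\qquad \pi^\beta\Oo_L\subset\Lambda\subset\pi^{-\beta}\Oo_L.$$
Choose a basis $e$ of $\Lambda$ and put $\lambda(\D):=v(\det\Phi)$. Let $\Ee(\D)$ be the lattice of those $P\in\Ps(\K_v)$ for which $\varphi_{c,e}^*P$ has coefficients in $\Oo_v$.
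\end{dfn}

Another choice of $c$ and $e$ composes $\varphi_{c,e}$ on the right with an affine automorphism defined over $\Oo_v$. So $\Ee(\D)$ depends only upon the isomorphism class of $(L,\D)$. Let $\deg\Ee(\D)$ be its length relative to the lattice spanned by the orbit sums, counted positively when $\Ee(\D)$ is larger. By the theory of elementary divisors, this is the least valuation of an $R\times R$ minor of $\varphi_{c,e}^*:\Ps(\K_v)\to\Pp(\K_v)$. If $\delta=0$ and $\D=\Oo_L$, then $\varphi_{c,e}$ can be taken to be the identity, and $\lambda(\D)=\deg\Ee(\D)=0$.

\begin{lem} \label{lem-local} If $\D$ has size at most $\beta$, then
$$\deg\Ee(\D)\geq Ru\Bigl(\frac Hm\,\lambda(\D)-C\beta\Bigr).$$
\end{lem}
\begin{pf} We first bound derivatives. The ring of integers of a field factor of $L$ is $\Oo_v[\theta]$, where the minimal polynomial $f$ of $\theta$ has $v(f'(\theta))\leq\delta$. Apply $\alpha\mapsto\alpha(h)$ to $f(\theta)=0$, and substitute $h=f'(\theta)^2h'$ and $\theta(h)=\theta+f'(\theta)\xi$. After division by $f'(\theta)^2$ we get $\xi=\xi^2A_1+h'A_2$, where $A_1,A_2$ are integral series in $\xi$ and $h'$. So $\xi$ is an integral series in $h'$. It follows that $v(D_j\sigma_i\alpha)\geq-2\delta j$ for $\alpha\in\Oo_L$. Since $v(D_j\pi^{-\beta})\geq-\beta-j$, we get
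\begin{equation} \label{eq-der} v(D_j\sigma_i\alpha)\geq-3\beta(j+1)\quad\text{for $\alpha\in\pi^{-\beta}\Oo_L$.}\end{equation}

The entries of $\Phi$ have valuation at least $-\beta$, and $\abs{\lambda(\D)}\leq(m+1)\beta$. The entries of $\Phi^{-1}$ thus have valuation at least $-2m\beta$. Write $\Phi=g_1\Delta g_2$, where $g_1,g_2$ are invertible integral matrices and $\Delta$ is diagonal, with entries of valuations $\alpha_1,\ldots,\alpha_m$. Then $\sum\alpha_i=\lambda(\D)$ and $\abs{\alpha_i}\leq2m\beta$.

Put $\gamma:=(2m+6)\beta$ and let $\Theta$ multiply the coordinate $X_{ij}$ by $\pi^{\gamma(j+1)}$. The map $\psi:=\Theta\,\Phi^{-1}\varphi_{c,e}\,\Theta^{-1}$ is given in order $j$ by
$$\psi(z)_j=\pi^{\gamma(j+1)}\Phi^{-1}J(c)_j+z_j+\sum_{a=1}^j\pi^{\gamma a}\,\Phi^{-1}(D_a\Phi)\,z_{j-a}.$$
By \eqref{eq-der} it has integral coefficients. We thus have
$$\varphi_{c,e}=g_1\,\Delta\,g_2\,\Theta^{-1}\,\psi\,\Theta,$$
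where every factor preserves $\Pp$ and is either integral or diagonal.

Apply the pull-backs by these factors, one at a time, to the wedge of the orbit sums in $\bigwedge^R\Pp$, and follow the least valuation of a coordinate. It starts at $0$, and an integral factor does not lower it. Say that a diagonal factor multiplies each monomial $M$ by an element of valuation $F(M)$. For any real $\mu$, it then adds at least $R\mu-\sum_{M\in\Mm}\abs{F(M)-\mu}$.

For $\Delta$ we have $F=\sum_i\alpha_i\deg_{I_i}$, where $I_i$ consists of the variables with first index $i$, and we take $\mu=uH\lambda(\D)/m$. For $\Theta^{\pm1}$ we have $F=\pm\gamma\,\wt$ and we take $\mu=\pm\gamma W$. The last two values of $\mu$ cancel. By Lemma~\ref{lem-conc}, each of the three sums over $\Mm$ is at most $CRu\beta$.
\end{pf}

\section{Counting representations in a finite group} \label{sec-finite}
\begin{thm} \label{thm-alg} Let $\Sigma$ be a finite set of places of $k(t)$. For $v\in\Sigma$, let $L_v$ be an \'etale algebra of degree $m$ over $k(t)_v$, with discriminant exponent $\delta_v$. Assume that $\sum_{v\in\Sigma}(1+\delta_v)\deg(v)\leq b$. Then there are at most $C(q,m,\epsilon)\,q^{\epsilon b}$ isomorphism classes of \'etale $k(t)$-algebras $L$ of degree $m$ which are unramified outside $\Sigma$ and have completion $L_v$ at each $v\in\Sigma$.
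\end{thm}

We may assume that $b$ is a large integer. We may also assume that $\infty\in\Sigma$, since there are boundedly many unramified local algebras of degree $m$. For each $L$, identify its completion at $\infty$ with $L_\infty$, and let $\Oo_L$ now be the integral closure of $k[t]$ in $L$. Discs and their sizes are defined over $k$ as they were over $\bar k$.

\subsection{Choosing a generator} \label{sec-gen}
\begin{lem} \label{lem-gen} There is a set of at most $(Cb)^m$ discs in $L_\infty$, all of size at most $Cb$, with the following property. For each $L$, one of these discs $c+\Lambda$ satisfies $L_\infty=\Oo_L\oplus\Lambda$, and the unique element $y$ of $\Oo_L\cap(c+\Lambda)$ generates $L$.
\end{lem}
\begin{pf} The module $\Oo_L$ and a lattice $\Lambda\subset L_\infty$ define a vector bundle on $\Pb^1$, with $H^0=\Oo_L\cap\Lambda$ and $H^1=L_\infty/(\Oo_L+\Lambda)$. When $\Lambda$ is the maximal order, this bundle is $\bigoplus\Oo(-a_i)$, where $a_i\geq0$ and $2\sum a_i\leq b$ is the degree of the discriminant.

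Fix a basis $\varepsilon_1,\ldots,\varepsilon_m$ of the maximal order of $L_\infty$ and consider the lattices with basis $t^{n_l}\varepsilon_l$. Begin with $n_l=b$ for all $l$, so that $H^1=0$ and $\dim H^0\leq m(b+1)$. If $H^0\neq0$, then after multiplying by a power of $t$ we find a section outside $t^{-1}\Lambda$. Lowering a suitable $n_l$ by one then lowers both $\dim H^0$ and the Euler characteristic by one. After at most $m(b+1)$ steps we have $H^0=H^1=0$. At most $(Cb)^m$ lattices arise.

There is an integral $\theta\in L_\infty$ with $v(\sigma_i\theta-\sigma_{i'}\theta)\leq b+m^2+1$ for all $i\neq i'$. Indeed, take a generator of the ring of integers of each field factor, which gives the inequality within each factor. Then add to these generators, one after the other, a suitable $\pi^a$ with $1\leq a\leq m^2+1$. Each pair of conjugates from different factors excludes at most one $a$.

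Put $c:=t^{2b+m^2+2}\theta$. The conjugates of elements of $\Lambda$ have valuation at least $-b$, so every element of $c+\Lambda$ has $m$ distinct conjugates.
\end{pf}

The characteristic polynomial of $y$ determines $L$. Its coefficients $f_1,\ldots,f_m$ lie in $k[t]$ and have degree at most $Cb$.

Put $N:=\lceil b/\sqrt s\,\rceil$. If $b$ is large in terms of $s$, there is an irreducible $G_0\in k[t]$ of degree $N$ whose place is not in $\Sigma$. Sort the pairs $(L,y)$ according to the disc of Lemma~\ref{lem-gen} and the residues of $f_1,\ldots,f_m$ modulo $G_0$. This gives at most
\begin{equation} \label{eq-classes} (Cb)^m\,q^{mN}\end{equation}
classes. Fix a nonempty class $T$.

\subsection{The auxiliary polynomials} Extend scalars to $\bar k$. For $(L,y)\in T$, define a disc $\D_v=y+\Lambda_v$ at each place $v$ of $\K$. At $\infty$ we take the disc of Lemma~\ref{lem-gen}. At a finite place, $\Lambda_v$ is $G_0$ times the maximal order. The isomorphism class of $\D_v$ is the same for all members of $T$. At a root of $G_0$, this holds because the algebra is split and the multiset of residues of $y$ is fixed. Hence the lattices $\Ee(\D_v)$ define a single vector bundle
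$$\Ee\cong\Oo(a_1)\oplus\cdots\oplus\Oo(a_R)$$
on $\Pb^1_{\bar k}$, with generic fiber $\Ps(\K)$, which depends only upon $T$.

For a given $(L,y)$, the bundle of Lemma~\ref{lem-gen} has no cohomology and so equals $\Oo(-1)^m$. The lattices $\Lambda_v$ therefore define the bundle $\Oo(-N-1)^m$. So there is a $\K$-basis $e$ of $L\otimes\bar k$ which is a basis of $\Lambda_v$ for all finite $v$, and such that $t^{-N-1}e$ is a basis of $\Lambda_\infty$. The product formula for $\det(\sigma_ie_l)^2\in\K^*$ gives $\sum_v\lambda(\D_v)=m(N+1)$.

The disc $\D_v$ has size at most $\delta_v$ at a finite ramified place, at most $1$ at a root of $G_0$, and at most $Cb$ at $\infty$. The other places contribute nothing to the degree of $\Ee$. Summing Lemma~\ref{lem-local} over $v$ and using $N\leq b$, we get
\begin{equation} \label{eq-deg} \sum_{i=1}^R(a_i-\mu)\geq-CRub,\qquad\text{where $\mu:=(N+1)uH$.}\end{equation}

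\begin{lem} \label{lem-van} A polynomial $P$ in the generic fiber of the summand $\Oo(a_i)$ vanishes to order at least $a_i/(N+1)$ at $J(y)$, for every $(L,y)\in T$.
\end{lem}
\begin{pf} Scale $P$ so that it lies in $\Ee(\D_v)$ for finite $v$ and in $t^{-a_i}\Ee(\D_\infty)$. Put $Q:=\varphi_{y,e}^*P$, and let $Q_a$ be its homogeneous part of ordinary degree $a$. The conditions at the finite places say that $Q$ has coefficients in $\bar k[t]$.

At $\infty$ we use the basis $t^{-N-1}e$. This amounts to substituting $t^{-N-1}(1+h/t)^{-N-1}z(h)$ for $z(h)$ in $Q$. Multiplication by $(1+h/t)^{-N-1}$ is a linear automorphism over $\Oo_\infty$. So the coefficients of $Q_a$ have valuation at least $a_i-a(N+1)$ at $\infty$. Being polynomials in $t$, they vanish when this number is positive. Since $\varphi_{y,e}(0)=J(y)$, the lemma follows.
\end{pf}

\begin{lem} \label{lem-space} There is a subspace $\Pp_0\subset\Pp(\K)$ of dimension at least $\abs{\Mm}/(2\,m!)$ and a number $\omega\geq u(H-Cb/N)$, such that every $P\in\Pp_0$ vanishes to order at least $\omega$ at $J(y)$ for every $(L,y)\in T$.
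\end{lem}
\begin{pf} Apply Lemma~\ref{lem-van} to one member of $T$. Since $\varphi_{y,e}^*$ is injective, for each real $x$ the number of $i$ with $a_i\geq x$ is at most the number of $M\in\Mm$ with $(N+1)\deg(M)\geq x$. Integrating over $x>\mu$ and using Lemma~\ref{lem-conc} gives
$$\sum_i\max(a_i-\mu,0)\leq(N+1)\sum_{M\in\Mm}\abs{\deg(M)-uH}\leq CRub.$$
With \eqref{eq-deg} this gives $\sum_i\abs{a_i-\mu}\leq C_1Rub$, where $C_1$ depends only upon $m$. So at least half of the $a_i$ are at least $\mu-2C_1ub$. Let $\Pp_0$ be spanned by these summands and apply Lemma~\ref{lem-van} again.
\end{pf}

\subsection{The count} \label{sec-count} Work over an algebraic closure of $\K$. Let $Z\subset\Ab^{m\kappa}$ be the locus where all $P\in\Pp_0$ vanish to order at least $\omega$. It contains the jets of all members of $T$. It is defined by equations of degree at most $W$, so by B\'ezout's theorem the degrees of its irreducible components add up to at most $W^{m\kappa}$.

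\begin{lem} \label{lem-dim} For each irreducible component $Z'$ of $Z$ there is a $Q\in\{p,p^2,\ldots,p^s\}$ such that the projection of $Z'$ to the coordinates with $j<Q$ has dimension $n_Q\leq CQb/(Ns)$.
\end{lem}
\begin{pf} Choose a transcendence basis $I$ of the function field of $Z'$ among the coordinates, greedily in order of increasing $j$. Then $n_Q$ is the number of $X_{ij}\in I$ with $j<Q$. Let $I'$ be the set of remaining variables.

Take a nonzero $P\in\Pp_0$ and substitute, for the variables in $I$, their values at the generic point of $Z'$. The result is a nonzero polynomial in the variables of $I'$ with a zero of order at least $\omega$. Hence $\deg_{I'}P\geq\omega$. So $\Pp_0$ meets the span of the monomials with $\deg_{I'}<\omega$ only in $0$, and a proportion at least $1/(2\,m!)$ of the monomials have $\deg_{I'}\geq\omega$. Lemma~\ref{lem-conc} then gives $\omega\leq uH(I')+Cu$. Since $H=H(I)+H(I')$, we find that $H(I)\leq Cb/N$. Finally,
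$$\sum_{a=1}^s\frac{n_{p^a}}{p^a}\leq\sum_{X_{ij}\in I}\;\sum_{p^a\geq j+1}p^{-a}\leq2H(I),$$
and we choose the smallest term on the left.
\end{pf}

\noindent{\em Proof of Theorem~\ref{thm-alg}: } Consider the members of $T$ whose jets lie on $Z'$, and take $Q$ from Lemma~\ref{lem-dim}. Write $f_l=\sum_{a<Q}t^af_{l,a}$ with $f_{l,a}\in k[t^Q]$. For $j<Q$ the operator $D_j$ is linear over $k[t^Q]$, and the matrix $(D_jt^a)_{j,a<Q}$ is unitriangular. The $f_{l,a}$ are thus fixed linear combinations of the $D_jf_l$ with $j<Q$. By the Leibniz rule, these are fixed polynomials of degree at most $m$ in the coordinates of $J(y)$ with $j<Q$.

So the point $(f_{l,a})\in\Ab^{mQ}$, which determines $L$, lies on a variety of dimension at most $n_Q$ whose degree is bounded in terms of $m$, $p$ and $s$. Its coordinates lie in a set $A$ with at most $q^{Cb/Q+1}$ elements. A variety of dimension $\nu$ and degree $\Delta$ has at most $\Delta\abs{A}^\nu$ points with coordinates in $A$, as one sees by slicing with coordinate hyperplanes. Summing over $Z'$ gives
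$$\abs{T}\leq C(q,m,s)\,q^{Cb^2/(Ns)}\leq C(q,m,s)\,q^{Cb/\sqrt s}.$$
After multiplying by \eqref{eq-classes}, the number of algebras is at most $C(q,m,s)\,b^m q^{Cb/\sqrt s}$. The constant in the exponent does not depend upon $s$, so it remains to take $s$ large in terms of $m$ and $\epsilon$. \qed

\subsection{Representations of $\Gamma$} We return to the notation of Section~\ref{sec-main}.

\begin{rmk} \label{rmk-few} For any $a\geq1$, a set of places of $k(t)$ of total degree $D$ has at most $q^{a+1}+D/a$ elements. It thus has $o(D)$ elements.
\end{rmk}

\begin{lem} \label{lem-res} Let $G$ be a finite group. For $v\in B$, let $\bar\tau_v:P_v\to G$ be a homomorphism that is trivial on the kernel of $\tau_v$. There are at most $C(q,n,G,\epsilon)\,q^{\epsilon b}$ continuous homomorphisms $\Gamma\to G$ whose restriction to each $P_v$ is conjugate to $\bar\tau_v$.
\end{lem}
\begin{pf} Such a homomorphism makes $G$ into a $\Gamma$-set, and so defines an \'etale $k(X)$-algebra $L$ of degree $\abs{G}$. Its upper ramification breaks at $v$ are at most $\Sw(\tau_v)$, so its discriminant exponent is at most $\abs{G}(1+\Sw(\tau_v))$. The discriminant of $k(X)$ over $k(t)$ has degree at most $2g_X+2n$. Hence $L$, as a $k(t)$-algebra, has degree at most $n\abs{G}$ and a discriminant of degree $O(b)$.

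Let $\Sigma$ consist of the places below $B$ and the branch places of $t$. It has total degree $O(b)$, so by Remark~\ref{rmk-few} there are $o(b)$ places $v$ of $k(X)$ above it. The decomposition group at $v$ is topologically generated by $P_v$ and two further elements. This leaves at most $\abs{G}^2$ possibilities for the completion of $L$ at $v$, and $q^{o(b)}$ possibilities for all of them together. Apply Theorem~\ref{thm-alg} to each.

Finally, a given $k(t)$-algebra $L$ has boundedly many structures of $k(X)$-algebra. Each determines the kernel of the homomorphism, and so leaves boundedly many homomorphisms.
\end{pf}

\section{Counting lifts} \label{sec-lifts}
In this section and the next, $C$ denotes constants that depend only upon $q,r,d$ and $w$. They do not depend upon $\ell$. Let $F$ be the geometric Frobenius.

\begin{lem} \label{lem-eta} For $\rho\in S(U,\tau)$, the number
$$\eta(\rho):=\det\bigl(q^{w+1}-q^wF\mid H^1_c(\bar U,\End\,\rho_\ell)\bigr)$$
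is a nonzero element of $\Oo_E$ that is independent of $\ell\neq p$. Its norm to $\Q$ has absolute value at most $q^{Cb}$.
\end{lem}
\begin{pf} The sheaf $\End\,\rho_\ell$ is pure of weight $0$, and $H^0_c=0$ since $U$ is affine. By \cite[Cor.~3.3.4]{DeW}, the eigenvalues $\alpha$ of $F$ on $H^1_c$ are algebraic, with all conjugates of absolute value at most $q^{1/2}$. The eigenvalues on $H^2_c$ have absolute value $q$. So $\det(1-TF\mid H^1_c)$ is the numerator, in lowest terms, of the $L$-function of $\End\,\rho_\ell$. The Euler product of this $L$-function lies in $E[[T]]$ and is independent of $\ell$. Hence $\eta(\rho)$ lies in $E$, is independent of $\ell$, and is nonzero.

If $\alpha'$ is a root of $f_{\rho,x}$ then $q^{w\deg(x)}/\alpha'$ is its complex conjugate. So the Frobenius eigenvalues of $(\End\,\rho_\ell)(-w)$ are algebraic integers. By Deligne's integrality theorem \cite[Exp.~XXI, 5.2.2]{SGA}, so are the eigenvalues $q^w\alpha$ on its cohomology with compact support. Thus $\eta(\rho)\in\Oo_E$.

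The breaks of $\End\,\rho_\ell$ at $v$ are at most $\Sw(\tau_v)$, so the Grothendieck-Ogg-Shafarevich formula gives $\dim H^1_c\leq Cb$. Every conjugate of a factor $q^{w+1}-q^w\alpha$ has absolute value at most $2q^{w+1}$, and the bound follows.
\end{pf}

\begin{ntn} For a prime $\ell>rd$ with $\ell\neq p$, let $E_\ell$ be the compositum of all extensions of $\Q_\ell$ of degree at most $rd$. Write $\Oo$ for its ring of integers and $\varpi$ for a uniformizer.
\end{ntn}

These extensions are tame, and the tame Galois group of $\Q_\ell$ has two topological generators. So their number is bounded in terms of $rd$, and $[E_\ell:\Q_\ell]\leq C$.

Each $\rho_\ell$ can be realized over $E_\ell$. Indeed, the Galois conjugates over $E\Q_\ell$ of a constituent of rank $r'$ are again constituents, so its trace field has degree at most $dr/r'$ over $\Q_\ell$. The constituent is realized over a further extension of degree at most $r'$. By choosing a stable lattice we regard $\rho_\ell$ as a homomorphism $\Gamma\to\GL_r(\Oo)$. Let $M$ be the module of $r\times r$ matrices over $\Oo$, with $\Gamma$ acting by conjugation through $\rho_\ell$, and put $M_j:=M/\varpi^jM$. Let $z_j(\rho)$ be the number of continuous $1$-cocycles $\Gamma\to M_j$.

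\begin{lem} \label{lem-coc} For all $j\geq0$ we have $z_j(\rho)\leq\abs{M_j}^3\,\abs{\Oo/\eta(\rho)}$.
\end{lem}
\begin{pf} There are at most $\abs{M_j}$ coboundaries. The quotient of $\Gamma$ by $\pi_1(\bar U)$ is $\hat\Z$, so the inflation-restriction sequence gives
$$z_j(\rho)\leq\abs{M_j}^2\,\abs{H^1(\bar U,M_j)^F}.$$
Put $V:=H^1(\bar U,M)$. Since $U$ is affine, $H^2(\bar U,M)=0$ and $H^1(\bar U,M_j)=V/\varpi^jV$. On this finite group, the kernel and the cokernel of $F-1$ have the same order.

The group $V[\varpi]$ is a quotient of $H^0(\bar U,M_1)$. So the torsion submodule $V_0$ of $V$ has at most $r^2$ generators, and it contributes a factor at most $\abs{M_j}$ to the cokernel. On the free module $V/V_0$, the cokernel of $F-1$ has order $\abs{\Oo/\det(1-F^{-1})}$. By Poincar\'e duality this determinant is $\prod(1-\alpha/q)$, with $\alpha$ as in the proof of Lemma~\ref{lem-eta}. It thus equals $\eta(\rho)$ up to a power of $q$, which is a unit in $\Oo$.
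\end{pf}

\begin{lem} \label{lem-lift} Let $T\subset S(U,\tau)$ be a nonempty set on which $\rho_\ell$ modulo $\varpi$ is constant. Then there is a $\rho\in T$ such that $\abs{T}\leq b^C\,\abs{\Oo/\eta(\rho)}$.
\end{lem}
\begin{pf} If $\rho\neq\rho'$, then by Theorem~\ref{thm-sep} some coefficient of some $f_{\rho,x}-f_{\rho',x}$ is a nonzero algebraic integer of degree at most $d^2$, whose conjugates have absolute value at most $b^C$. If $\rho_\ell\equiv\rho'_\ell$ modulo $\varpi^i$, then $\varpi^i$ divides its norm, and so $\abs{\Oo/\varpi^i}\leq b^C$. There is therefore a $j\geq0$ with $\abs{M_j}\leq b^C$ such that the members of $T$ are distinct modulo $\varpi^{j+1}$.

For $\rho\in T$ and $i\geq1$, consider the $\rho'\in T$ with $\rho'_\ell\equiv\rho_\ell$ modulo $\varpi^i$. Let $c_i(\rho)$ be the number of their reductions modulo $\varpi^{i+1}$. Write $\rho'_\ell=(1+\varpi^i\xi)\rho_\ell$. Then $\xi$ modulo $\varpi^i$ is a cocycle with values in $M_i$, and $\xi$ modulo $\varpi$ determines $\rho'_\ell$ modulo $\varpi^{i+1}$. The cocycles with values in $M_i$ that vanish modulo $\varpi$ are those with values in $\varpi M_i\cong M_{i-1}$. Hence $c_i(\rho)\leq z_i(\rho)/z_{i-1}(\rho)$, and
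$$\prod_{i=1}^jc_i(\rho)\leq z_j(\rho).$$

The reductions of the members of $T$ modulo $\varpi,\ldots,\varpi^{j+1}$ form a rooted tree whose leaves are the members of $T$. Descend from the root, choosing a child uniformly at each step. We reach $\rho$ with probability $\prod_{i=1}^jc_i(\rho)^{-1}$, and for some $\rho$ this is at most $1/\abs{T}$. For this $\rho$ we have $\abs{T}\leq z_j(\rho)$, and we apply Lemma~\ref{lem-coc}.
\end{pf}

\section{The two counts joined} \label{sec-proof}
\noindent{\em Proof of Theorem~\ref{thm-main}: } Let $Y\geq1$ and consider the first $Y$ primes $\ell>rd$ different from $p$. For $\rho\in S(U,\tau)$, the norm of $\eta(\rho)$ is a nonzero integer of absolute value at most $q^{Cb}$. So for one of these primes its $\ell$-part is at most $q^{Cb/Y}$. Let $S_\ell$ be the set of $\rho$ for which $\ell$ has this property. Since $\eta(\rho)$ divides its norm and $[E_\ell:\Q_\ell]\leq C$, we have, with a new $C$,
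$$\abs{\Oo/\eta(\rho)}\leq q^{Cb/Y}\quad\text{for all $\rho\in S_\ell$.}$$

Sort the members of $S_\ell$ by the reduction $\Gamma\to\GL_r(\Oo/\varpi)$ of $\rho_\ell$. The group $P_v$ acts through a finite $p$-group, so the restriction of the reduction to $P_v$ is semisimple. By Theorem~\ref{thm-comp} and the Brauer-Nesbitt theorem, it is determined up to conjugacy by $\tau_v$, and it is trivial on the kernel of $\tau_v$. By Lemma~\ref{lem-res} there are thus at most $C(q,n,r,d,\ell,\epsilon)\,q^{\epsilon b/3}$ reductions. By Lemma~\ref{lem-lift}, each comes from at most $b^Cq^{Cb/Y}$ members of $S_\ell$.

The constant $C$ is independent of $\ell$ and $Y$. Choose $Y$ so that $C/Y\leq\epsilon/3$ and sum over the $Y$ primes. Taking $b$ as small as allowed, we get the theorem. \qed

\section{Results for cusp forms and for families} \label{sec-results}
The implied constants in this section depend only upon $q$, $n$, $\epsilon$ and the numerical invariants that are fixed in each statement.

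\subsection{Cusp forms} By the Hecke field of an automorphic representation we mean the field generated by the symmetric functions of its unramified Satake parameters.

\begin{thm} Fix $r$ and $d$. There are $O(q^{\epsilon b(U)})$ cuspidal automorphic representations of $\GL_r$ over $k(X)$ with central character of finite order and Hecke field of degree at most $d$, which are unramified on $U$ and have tame parameters at $B$.
\end{thm}
\begin{pf} By \cite{La} these correspond to distinct irreducible tame local systems with determinant of finite order. By \cite[Thm.~VII.6]{La}, the Frobenius eigenvalues at $x$ have weight $0$ and become algebraic integers after multiplication by $q^{r\deg(x)}$. A Tate twist therefore has type $(r,d,2r)$, and Theorem~\ref{thm-main} applies.
\end{pf}

\begin{exa} A square-free conductor forces tameness. So over a fixed function field there are $O(\abs{N}^\epsilon)$ such forms of square-free conductor $N$, where $\abs{N}=q^{\deg N}$. On a hyperelliptic curve of genus $g$ there are $O(q^{\epsilon g})$ such forms that are everywhere unramified.
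\end{exa}

\subsection{Point counts of families}
\begin{thm} \label{thm-fam} Fix $r$, $e$ and $g$.
\begin{itemize}
\item[(1)] Assume $p>r+1$. Consider the smooth proper families $\mathcal Y\to U$ whose fibers have dimension at most $e$ and Betti numbers at most $r$. They give $O(q^{\epsilon b(U)})$ different functions $(x,i)\mapsto\abs{\mathcal Y_x(k(x)_i)}$, where $k(x)_i$ is the extension of $k(x)$ of degree $i$.
\item[(2)] Assume $p>2g+1$. There are $O(q^{\epsilon b(U)})$ isogeny classes of abelian varieties of dimension $g$ over $k(X)$ with good reduction on $U$. For those with semistable reduction this holds in every characteristic.
\end{itemize}
\end{thm}
\begin{pf} By \cite[Cor.~3.3.9]{DeW}, the semisimplification of the $w$th higher direct image of $\Qb_{\ell_0}$ has type $(r',1,w)$ for some $r'\leq r$. Take $\ell_0$ to be a primitive root modulo $p$. The $p$th cyclotomic polynomial is then irreducible over $\Q_{\ell_0}$, so $\GL_{r'}(\Q_{\ell_0})$ has no element of order $p$. Hence these local systems are tame. They determine the point counts, and (1) follows from Theorem~\ref{thm-main}.

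In (2) we only need $H^1$. It is tame by the same argument, or because inertia acts unipotently in the semistable case. It is semisimple and determines the isogeny class, by the theorem of Zarhin and Mori, see \cite[Ch.~XII]{MB}.
\end{pf}

\subsection{Points of $\Hh_g$} For hyperelliptic curves we can count isomorphism classes. Pull-back by Frobenius gives infinitely many families, and we exclude these as follows. Call a family of hyperelliptic curves \emph{separable} if some cross-ratio of four of its branch points has nonzero differential. For $g=1$ we consider elliptic curves, and then the condition says that the $j$-invariant is not a $p$th power.

\begin{thm} Fix $g\geq1$ and assume $p>2g+1$. There are $O(q^{\epsilon b(U)})$ isomorphism classes of separable smooth families of hyperelliptic curves of genus $g$ over $U$.
\end{thm}
\begin{pf} The $4$-torsion of the Jacobian is tame, by the proof of Theorem~\ref{thm-fam} together with Theorem~\ref{thm-comp}. By Lemma~\ref{lem-res} we may fix the connected cover $U'\to U$ that splits it. This cover has bounded degree, so by Remark~\ref{rmk-few} it has $o(b(U))$ closed points at infinity. The units on $U'$ thus have $q^{o(b(U))}$ classes modulo $p$th powers.

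Consider the functions $\lambda$ such that $\lambda$ and $1-\lambda$ are units on $U'$ and $d\lambda\neq0$. Such a $\lambda$ is determined by the ratio of $d\lambda/\lambda$ and $d(1-\lambda)/(1-\lambda)$, and hence by the classes of $\lambda$ and $1-\lambda$. So there are $q^{o(b(U))}$ of them.

Over $U'$ the branch points are disjoint sections, which we normalize to be $0,1,\infty,x_1,\ldots,x_{2g-1}$ with $dx_1\neq0$. For each $i$, either $x_i$ or $x_i/x_1$ is a function $\lambda$ as above. This leaves $q^{o(b(U))}$ sets of branch points. Two families with the same branch points are quadratic twists of each other over $U'$, and the twist is trivial because both have constant $4$-torsion. Finally, the degree of $U'\to U$ and the order of the automorphism group are bounded, so a family over $U'$ has boundedly many descents to $U$.
\end{pf}

For $g=1$ and $X=\Pb^1$ this is the prediction of \cite{BS}, over $k(t)$ with $p\geq5$.

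\end{document}
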